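# Local Well-Posedness for the Inhomogeneous Navier–Stokes Equations with Space-Time White Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and pathwise uniqueness for the incompressible Navier–Stokes equations with variable density on the two-dimensional torus, forced by space-time white noise. This extends the local theory of [DPD02] beyond fluids of constant density. The velocity is a distribution which transports the density without diffusion, and the density is in turn the leading coefficient of the momentum equation. We allow any positive initial density of Hölder exponent greater than $1/2$, with no smallness condition. Solutions driven by mollified noise converge, and only the pressure has to be renormalised. The same results hold in every dimension for noises that produce a velocity no rougher than a log-correlated field.

## 1. Introduction

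A viscous incompressible fluid of variable density, subject to a random force $\xi$, is described by

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\Delta u+\nabla\pi=\xi,\qquad \operatorname{div}u=0. \tag{1.1}
$$

The deterministic theory goes back to [Kaz74, LS78]; see also [Lio96, DM12, DM19].

When the density is constant, very rough forcing is well understood. Da Prato and Debussche [DPD02] solved the two-dimensional equation with space-time white noise. Global existence and ergodicity without an explicit invariant measure were obtained in [HR24, HZ24], and the three-dimensional local theory is due to [ZZ15].

For variable density, weak solutions with random forcing were constructed in [Yas92, CE06, San10]. Uniqueness is addressed in [LMZ24] for noise coefficients with three bounded derivatives. All of these works concern solutions of finite energy. To our knowledge, neither existence nor uniqueness was known for any noise that makes the velocity a distribution.

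There are three obstacles to passing from the first group of results to the second.

1. The density is the leading coefficient of the momentum equation. Singular SPDEs with prescribed, sufficiently regular coefficients are treated in [BSS25], and those whose coefficients are functions of the parabolic unknown in [OW19, FG19, GH19]. Here the coefficient solves a transport equation, which has no smoothing effect.

2. That transport equation is critical. Up to better behaved terms, the time integral of $u$ is a Brownian vector field which is only log-Lipschitz. Such fields degrade the regularity exponent of a transported quantity as time passes; see [BC94] and the sharp result of [BG26] for the critical Kraichnan model. One therefore cannot expect a Lipschitz flow, as required by the Lagrangian coordinates of [DM12]. Linear transport in the still rougher regime is studied in [LJR02, LP26], for prescribed Gaussian velocities.

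3. The difference of two densities is controlled linearly by the distance between their flows only in spaces of negative regularity. Uniqueness requires multiplying this difference by the distributions $u$ and $u\otimes u$, and these products have no deterministic bound.

We overcome these obstacles in Theorem 2.3 below.

### 1.1 Notations and Conventions

We work on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge2$. The letters $H,K,M,N,\Lambda$ denote dyadic integers, and $\ell_N=\log 2N$.

Fix a smooth radial $\vartheta$ which equals $1$ for $|k|\le1$ and is supported in $\{|k|<2\}$. For real $A\ge 1$ let $P_{\le A}=\vartheta(D/A)$. Set $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $f_N=P_Nf$, $f_{\le N}=P_{\le N}f$, $f_{<N}=f_{\le N}-f_N$ and $f_{\le\infty}=f$. The norm of $C^\alpha$ is $\|f\|_\alpha=\sup_NN^\alpha\|f_N\|_\infty$. We freely use Bernstein's inequalities and the bound $\|fg\|_{-\alpha}\lesssim\|f\|_\beta\|g\|_{-\alpha}$ for $0<\alpha<\beta$; see [BCD11].

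The Leray projection $\Pi$ acts as the identity on constants. We set

$$x\odot y=\tfrac12(x\otimes y+y\otimes x)-\tfrac1d(x\cdot y)\,\mathrm{Id}.$$

A *kernel at scale $N$* is a function $k$ with $|k|+N^{-1}|\nabla k|\lesssim\omega_N$, where $\omega_N(x)=N^d(1+N|x|)^{-d-2}$. The kernel $\check P_N$ of $P_N$ is an example. So is the kernel of $e^{cN^2t}e^{t\Delta/r}\Pi P_N$ for small $c>0$, uniformly for bounded $t$ and for $r$ in a compact subset of $(0,\infty)$. The same holds for its $r$-derivative and its rescaled spatial derivatives.

## 2. Setting and Main Results

Fix $\frac12<\gamma<\gamma_0<1$ and $I=[\rho_-,\rho_+]\subset(0,\infty)$, and set $\kappa=(\gamma-\frac12)/100$. Let $\mathcal W$ be a cylindrical Wiener process on $L^2(\mathbb T^d;\mathbb R^d)$ for a filtration $(\mathcal F_t)$ satisfying the usual conditions.

**Definition 2.1.** For $\nu\in(0,1]$, let $\mathcal S_\nu$ be the set of radial functions $\chi:\mathbb R^d\to\mathbb R$ with

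$$|\partial^j\chi(k)|\le\nu(1+|k|)^{1-d/2-|j|},\qquad |j|\le d+2 .$$

We take $\xi=\chi(D)\partial_t\mathcal W$ and write $W=\chi(D)\Pi\mathcal W$.

For $d=2$ the constant symbol is allowed, and it gives space-time white noise. The condition $\nu\le1$ is no restriction, since passing to $(\mu\rho,\mu^{-1}u)(t/\mu)$ divides the noise intensity by $\sqrt\mu$.

The tensors $\rho u\otimes u$ and $\rho u\odot u$ differ by a multiple of the identity, which we absorb into the pressure. The next definition includes a family of truncated equations. Initial data are always deterministic, with $\rho_0$ valued in $I$ and $\operatorname{div}u_0=0$.

**Definition 2.2.** Let $n$ be dyadic or infinite, and let $\tau$ be a bounded stopping time. An *$n$-solution* on $[0,\tau]$ is an adapted pair $(\rho,u)$, stopped at $\tau$, with the following properties almost surely.

1. $\rho\in C([0,\tau];C^\gamma)$ takes values in $I$.
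2. $u$ is divergence free and belongs to $C([0,\tau];C^{-\alpha})$ for all $\alpha>0$.
3. If $n=\infty$, then $u_{\le H}\odot u_{\le H}$ converges in each of these spaces, and we call its limit $\Theta$. If $n<\infty$, we set $\Theta=u_{\le n}\odot u_{\le n}$.
4. With $v=u_{\le n}$, $m=\Pi(\rho u)$ and $Q=\rho\Theta$,
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad dm=(\Delta u-\Pi\operatorname{div}Q)\,dt+dW. \tag{2.1}$$

A *solution* is an $\infty$-solution.

When $u$ is a continuous function, a solution satisfies (1.1) in the usual weak sense. We write

$$\mathcal N(t)=\|\rho(t)\|_\gamma+\|u(t)\|_{-\kappa}+\|\Theta(t)\|_{-\kappa}.$$

For two such triples, $\operatorname{dist}(t)$ denotes the same norm of their difference.

### 2.1 Statement of Main Result

**Theorem 2.3.** There is $c_*>0$, depending only on $d,\gamma,\gamma_0,\rho_\pm$, such that the following holds with $T_*=c_*\nu^{-2}$. Let $\chi\in\mathcal S_\nu$, let $\rho_0,u_0\in C^{\gamma_0}$, and let $R>\mathcal N(0)$.

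1. *Existence.* There is a solution on $[0,\tau_R]$, where $\tau_R=T_*\wedge\inf\{t:\mathcal N(t)\ge R\}$. In particular $\tau_R>0$ almost surely.
2. *Uniqueness.* Two solutions with the same data and noise agree almost surely for as long as both are defined.
3. *Convergence.* Let $\chi_j\in\mathcal S_\nu$ converge pointwise to $\chi$, and let $(\rho_0^j,u_0^j)\to(\rho_0,u_0)$ in $C^{\gamma_0}$. Then the corresponding solutions satisfy
$$\mathbb P(\tau^j_{R+1}<\tau_R)\to0,\qquad \sup_{t\le\tau_R\wedge\tau^j_{R+1}}\operatorname{dist}_j(t)\to0\quad\text{in probability}.$$

The third statement applies to spatial mollification by any smooth radial mollifier, and shows that the limit does not depend on the mollifier. It also gives long existence times for weak noise.

**Corollary 2.4.** Let $d=2$, let $\xi$ be $\nu$ times space-time white noise, and assume in addition that $u_0\in H^1$. For every $T$, the solution exists on $[0,T]$ with probability tending to one as $\nu\to0$. It converges there in probability to the solution of the unforced equation.

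**Remark 2.5.** For fixed $\nu$ our result is local in time. We do not exclude blow-up of $\mathcal N$, and we do not claim that the exponent $1/2$ is optimal. The force is additive in the momentum; forces of the form $\rho\xi$ are not covered.

### 2.2 Strategy of Proof

We first compare $m$ with the Gaussian solutions of the Stokes equation at constant density $r$. We estimate these uniformly in $r$ and then substitute the true density. This technique comes from [OW19, FG19, GH19] and is developed for general variable coefficient operators in [BSS25].

Next we study the flow of $u_{\le\Lambda}$. The momentum equation expresses each block of $\nabla u$ along a trajectory as a total derivative, a martingale and a bounded drift. We remove the total derivatives one at a time, in a multiscale form of the corrector method [PSV77]. Each block then adds a bounded amount to the growth rate of moments, so the total rate is of order $\nu^2\log\Lambda$.

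Finally, the density varies slowly compared with the velocity at the same frequency. We exploit this by conditioning on a slightly earlier time, as in [DR14, Lê20]. The singular products then become conditionally Gaussian expressions, which can be bounded linearly in the distance between the flows. As in Yudovich's argument [Yud63], the truncation error beats the logarithmic growth rate on a short time interval.

### 2.3 Article Structure

Sections 3, 4 and 5 carry out these three steps. Section 6 constructs the truncated solutions and proves the main results.

From now on $T<\infty$ is fixed. Implicit constants, and constants called $C$, may depend on $d,\gamma,\gamma_0,\rho_\pm,\nu,T$, on the exponents in the statement at hand, and on the number $R$ of Assumption 3.6. They do not depend on $n$, $\Lambda$ or $\chi\in\mathcal S_\nu$. Constants called $C_*$ depend only on $d$ and $\rho_\pm$.

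## 3. Frozen Coefficient Expansions

### 3.1 The Gaussian Family

For $r\in I$ and $\sigma\le t$, let

$$Z^{r,\sigma}(t)=\int_\sigma^te^{(t-s)\Delta/r}\,dW(s),\qquad Z^r=Z^{r,0}.$$

Integration by parts in time defines each block simultaneously for all $r$. Primed objects are built from a second symbol $\chi'\in\mathcal S_\nu$ and the same $\mathcal W$. In this subsection, $Z$ and $\tilde Z$ may each be primed or unprimed.

Itô's isometry and summation by parts in the Fourier variable give, for $N\ge2$,

$$
\big|\mathbb E\,Z_N^r(t,x)\otimes\tilde Z_M^{\tilde r}(s,y)\big|\le C_*\nu^2\,\mathbf 1_{N/2\le M\le2N}\,e^{-cN^2|t-s|}(1+N|x-y|)^{-d-1}. \tag{3.1}
$$

The same bound holds for derivatives in $r,\tilde r$ and for any starting time $\sigma$. For $N=1$ it holds with a constant depending on $T$.

The law of $\mathcal W$ is invariant under signed permutations of the coordinates. A matrix commuting with all of these is a multiple of the identity. Hence, for any starting time,

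$$\mathbb E\,Z_N^r(t,x)\odot\tilde Z^{\tilde r}_M(t,x)=0. \tag{3.2}$$

**Lemma 3.1.** Let $G_1,G_2$ be jointly Gaussian fields on $\mathbb T^d$. Suppose that $G_1$ is centred with covariance $O((1+H|x-x'|)^{-d-1})$, and that $\mathbb E|G_2(y)|^2\le A^2$. Let $\mu$ be a signed measure such that the first marginal of $|\mu|$ has density $\bar k$. Then for $p<\infty$,

$$\Big\|\int\big(G_1(x)\otimes G_2(y)-\mathbb E\,G_1(x)\otimes G_2(y)\big)\,\mu(dx,dy)\Big\|_{L^p(\Omega)}\lesssim AH^{-d/2}\|\bar k\|_{L^2}.$$

*Proof.* Splitting $G_2$ into its mean and its centred part gives an element of the first chaos plus an element of the second. We may therefore take $p=2$. Symmetrisation does not increase the norm of a chaos kernel, so both variances are bounded by a multiple of

$$A^2\iint\bar k(x)\bar k(x')(1+H|x-x'|)^{-d-1}dx\,dx'\lesssim A^2H^{-d}\|\bar k\|_{L^2}^2.\qquad\square$$

Let $\mathcal Z(t_1)$ be the smallest number $\mathcal Z$ such that, for all $s,t\le t_1$, $M\le N$, $r,\tilde r\in I$ and $x,y$, and for both symbols,

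$$\|Z_N^r(t)\|_\infty\le\mathcal Z\ell_N,\qquad\|W_N(t)-W_N(s)\|_\infty\le\mathcal ZN^{1+\kappa}|t-s|^{1/2-\kappa}, \tag{3.3}$$

$$\|P_{\le\sqrt N}(Z^r_N\odot Z_M^r)(t)\|_\infty\le\mathcal ZN^{-1/4}, \tag{3.4}$$

$$\Big|\int_{(t-N^{-3/2})_+}^t(1-\mathbb E)\big[Z_N^r(s,x)\otimes\tilde Z^{\tilde r}_M(s,y)\big]ds\Big|\le\mathcal ZN^{-3/2-1/8}. \tag{3.5}$$

The process $\mathcal Z$ is adapted, non-decreasing and left-continuous.

**Lemma 3.2.** We have $\mathbb E\mathcal Z(T)\lesssim1$.

*Proof.* At fixed parameters, the four quantities lie in the first or second chaos. By (3.1), (3.2) and Lemma 3.1, their $L^2(\Omega)$ norms are at most of order $1$, $N|t-s|^{1/2}$, $N^{-1/2}$ and $N^{-3/2-1/4}$ respectively. In $L^2(\Omega)$ they are $\frac12$-Hölder in all parameters, with constants polynomial in $N$.

By interpolation and Kolmogorov's criterion with high moments, taking suprema costs an arbitrarily small power of $N$. This treats the last three quantities. For the first, take a net of polynomial size in $N$ which is fine enough to make the discretisation error $O(N^{-1})$ in mean. The maximum over the net exceeds $A\ell_N$ with probability at most $CN^Ce^{-cA^2\ell_N^2}$, and we sum over $N$. $\square$

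### 3.2 Deterministic Estimates

In this subsection $\rho$ takes values in $I$, $\|\rho\|_\gamma\lesssim1$ and $\alpha\in(0,\gamma)$.

**Lemma 3.3.** If $k$ is a kernel at scale $N$, $r\in I$ and $\varepsilon=N^{-\gamma}+|r-\rho(x)|$, then

$$\big|k*((\rho-r)f)(x)\big|\lesssim\varepsilon N^\alpha\|f\|_{-\alpha}.$$

*Proof.* The function $k(x-\cdot)(\rho-r)$ has $L^1$ norm $O(\varepsilon)$. Its increment by $z$ has $L^1$ norm $O(\varepsilon(N|z|)^\gamma)$. Its block at frequency $M$ therefore has $L^1$ norm $O(\varepsilon\min(1,(N/M)^\gamma))$. Pair with $f$ and sum over $M$. $\square$

**Lemma 3.4.** The map $u\mapsto\Pi(\rho u)$ is invertible on the divergence free fields in $C^{-\alpha}$. Its inverse $\mathsf T_\rho$ has norm $O(1)$.

*Proof.* Let $f=\Pi(\rho u)$. Lemma 3.3 gives $\|\rho u_N-f_N\|_\infty\lesssim N^{\alpha-\gamma}\|u\|_{-\alpha}$, and so

$$\|u\|_{-\alpha}\lesssim\|f\|_{-\alpha}+\|u\|_{-1}.$$

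If $f=0$, the first bound shows that $u\in C^{\gamma-\alpha}$. Then $\int\rho|u|^2=0$, so $u=0$.

Suppose that $\|u_j\|_{-\alpha}=1$ and $\Pi(\rho_ju_j)\to0$ in $C^{-\alpha}$. A subsequence of $(\rho_j,u_j)$ converges in $C^{\gamma'}\times C^{-\alpha'}$ for $\alpha<\alpha'<\gamma'<\gamma$. The limit satisfies $\Pi(\rho u)=0$, and $u\neq0$ by the displayed bound. This contradiction proves $\|u\|_{-\alpha}\lesssim\|f\|_{-\alpha}$. Surjectivity follows by the method of continuity, deforming $\rho$ to a constant. $\square$

**Lemma 3.5.** Assume also that $\|\rho(t)-\rho(s)\|_\infty\lesssim|t-s|^{\gamma/2}$. Let $u$ be divergence free, and suppose that

$$m=\Pi(\rho u+g),\qquad dm=(\Delta u+F)dt+dV.$$

Let $r\in I$, $\sigma\le t$ and $\varepsilon=N^{-\gamma}+|r-\rho(t,x)|$. Then, at the point $x$,

$$
\begin{aligned}
m_N(t)={}&e^{(t-\sigma)\Delta/r}m_N(\sigma)+\int_\sigma^te^{(t-s)\Delta/r}\big(dV_N+(F_N-r^{-1}\Delta\Pi g_N)\,ds\big)\\
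&+O\Big(\varepsilon N^{2+\alpha}\int_\sigma^te^{-cN^2(t-s)}\|u(s)\|_{-\alpha}ds\Big),\\
ru_N(t)={}&m_N(t)-\Pi g_N(t)+O(\varepsilon N^\alpha\|u(t)\|_{-\alpha}).
\end{aligned}
$$

*Proof.* We have $ru=m-\Pi g+\Pi((r-\rho)u)$, so the second formula is Lemma 3.3. For the first, insert this identity into the equation, use Duhamel's formula, and apply Lemma 3.3 at time $s$. The additional factor $|t-s|^{\gamma/2}$ becomes $N^{-\gamma}$ after decreasing $c$. $\square$

### 3.3 The Structure of Solutions

The following is in force until the end of Section 5.

**Assumption 3.6.** We are given an $n$-solution $(\rho,u)$ with symbol $\chi$ and an $n'$-solution $(\rho',u')$ with symbol $\chi'$, possibly equal. Both are defined on $[0,\tau]$ with $\tau\le T$. Moreover $\|u_0\|_\gamma,\|u_0'\|_\gamma\le R$, and $\mathcal N,\mathcal N',\mathcal Z\le R$ on $[0,\tau]$.

Pathwise statements refer to times in $[0,\tau]$ and apply to both solutions. Set

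$$\Theta^H=u_H\odot(u_{\le H}+u_{<H}),\qquad\text{so that}\qquad\Theta=\sum_{H\le n}\Theta^H.$$

For $N\ge2$ we can rewrite (2.1) as

$$u_N\,dt=\Delta^{-1}\big(dm_N+\Pi\operatorname{div}Q_N\,dt-dW_N\big). \tag{3.6}$$

**Proposition 3.7.** With $h=|t-s|$, $r\in I$ and $\alpha\in(0,\frac12]$,

$$\|\partial_t\rho\|_{\gamma-1-\kappa}\lesssim1,\qquad\|\rho(t)-\rho(s)\|_\infty\lesssim h^{\gamma/2},\qquad\|\rho(t)-\rho(s)\|_{2\kappa}\lesssim h^{\gamma/2-\kappa}, \tag{3.7}$$

$$|m_N-Z_N^r|+|ru_N-Z^r_N|\lesssim(N^{-\gamma}+|r-\rho|)N^\kappa,\qquad\|u_N\|_\infty+\|m_N\|_\infty\lesssim\ell_N, \tag{3.8}$$

$$\|\Theta^H\|_\infty\lesssim\ell_H^3,\qquad\|\Theta^H\|_{-\alpha}\lesssim H^{-\alpha/3}, \tag{3.9}$$

$$\|u(t)-u(s)\|_{-1/2}\lesssim h^{1/4-2\kappa},\qquad\Big\|\int_s^tu\Big\|_{1-\kappa}\lesssim h^{1/2-\kappa}. \tag{3.10}$$

*Proof.* Since $\partial_t\rho=-\operatorname{div}((\rho-r)v)$ for any constant $r$, Lemma 3.3 gives the first bound in (3.7). Thus $\|\rho_N(t)-\rho_N(s)\|_\infty\lesssim N^{-\gamma}\min(1,N^2h)$, which gives the other two.

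For (3.8), use Lemma 3.5 with $g=0$, $\sigma=0$ and $\alpha=\kappa$. The initial datum contributes $O(N^{-\gamma})$, and $Q$ contributes $O(N^{\kappa-1})$. The logarithmic bounds follow from (3.3) with $r=\rho(t,x)$.

The first part of (3.9) is now immediate. For large $H$, only products $u_H\odot u_M$ with $M\ge H/8$ contribute to $P_{\le\sqrt H}\Theta^H(x)$. Replace both factors using (3.8), with the single value $r=\rho(t,x)$. The error is $O(H^{-\gamma/2+2\kappa})$, so (3.4) gives $\|P_{\le\sqrt H}\Theta^H\|_\infty\lesssim H^{-1/4}$. The higher frequencies contribute $O(H^{-\alpha/2}\ell_H^3)$ to the $C^{-\alpha}$ norm.

Next, (2.1) and (3.3) give

$$\|m_N(t)-m_N(s)\|_\infty\lesssim\min\big(N^\kappa,\;N^{2+\kappa}h+N^{1+\kappa}h^{1/2-\kappa}\big).$$

Hence $m$ satisfies the first bound of (3.10). So does $u$, by Lemma 3.4 and the identity

$$\Pi\big(\rho(s)(u(t)-u(s))\big)=m(t)-m(s)-\Pi\big((\rho(t)-\rho(s))u(t)\big). \tag{3.11}$$

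Finally, $\|\int_s^tu_N\|_\infty\lesssim N^{\kappa-1}h^{1/2-\kappa}$ follows from (3.8) if $N=1$ or $h\le N^{-2}$, and from (3.6) otherwise. $\square$

We also need a version of (3.8) that is suited to conditioning. Set $h_H=H^{-2+2\kappa}$.

**Lemma 3.8.** Let $\sigma\le s\le\sigma+2h_H$ be deterministic times and let $M\le32H$. Define

$$G_M(x)=r^{-1}Z_M^{r,\sigma}(s,x)\big|_{r=\rho(\sigma,x)}.$$

There is an $\mathcal F_\sigma$-measurable field $U_M$ with $\|U_M\|_\infty\lesssim\ell_M$ such that, on $\{s\le\tau\}$,

$$\|u_M(s)-U_M-G_M\|_\infty\lesssim H^{-1/2+5\kappa}.$$

One may take $U_M=0$ if $M\ge H/4$ and either $\sigma=0$ or $s-\sigma\ge h_H$.

*Proof.* Put $r=\rho(\sigma,x)$. Lemma 3.5 gives

$$m_M(s)=e^{(s-\sigma)\Delta/r}m_M(\sigma)+rG_M+O(H^{-\gamma+4\kappa}).$$

Apply $P_M$ to (3.11) between the times $\sigma$ and $s$. Lemma 3.3 with $\alpha=\frac12$, together with (3.7) and (3.10), yields

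$$r(u_M(s)-u_M(\sigma))=m_M(s)-m_M(\sigma)+O(H^{-1/2+5\kappa}).$$

We can thus take $U_M=u_M(\sigma)+r^{-1}(e^{(s-\sigma)\Delta/r}-1)m_M(\sigma)$.

For the last claim, use (3.8) instead. The difference $Z^r_M(s)-Z_M^{r,\sigma}(s)=e^{(s-\sigma)\Delta/r}Z_M^r(\sigma)$ is either zero or $O(\ell_He^{-cH^{2\kappa}})$. $\square$

Conditionally on $\mathcal F_\sigma$, the fields $G_M$ are centred and jointly Gaussian. Their covariances obey (3.1), because that bound is uniform in the two frozen parameters.

## 4. Lagrangian Estimates

Fix $t_0\in[0,T]$, and let $X_t$, $t_0\le t\le\tau$, be the flow of $v_{\le\Lambda}$ with $X_{t_0}=\mathrm{id}$. It is smooth in space and preserves volume. We lift trajectories to $\mathbb R^d$. A path is called *slow* if $|x_t-x_s|\lesssim|t-s|^{1-\kappa}$.

### 4.1 Approximate Characteristics

**Lemma 4.1.** The trajectories of $X$ are slow, and $|\rho(t,X_t(x))-\rho(t_0,x)|\lesssim\Lambda^{-\kappa}$.

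*Proof.* Let $A<\infty$ be the $(1-\kappa)$-Hölder constant of a trajectory over intervals of length at most $h_0\le1$. Take such an interval, of length $h$. The blocks with $N\le h^{-2/3}$ displace the trajectory by $O(h^{1-\kappa})$.

For larger $N$, cut the interval into windows of length comparable to $N^{-3/2}$, and freeze the position on each window. By (3.8) and (3.10), the block displaces the trajectory by $O(hN^{-1/5}(1+A))$. Therefore $A\lesssim1+h_0^\kappa A$, and we choose $h_0$ small.

For the second claim we use the commutator of [CET94]. We have

$$\tfrac d{dt}\rho_{\le\Lambda}(t,X_t)=B(v,\rho)(t,X_t),\qquad B(w,f)=\operatorname{div}\big(w_{\le\Lambda}f_{\le\Lambda}-(wf)_{\le\Lambda}\big).$$

For $\alpha,\beta<1$ with $\alpha+\beta>0$,

$$\|B(w,f)\|_\infty+\Lambda^{-1}\|\nabla B(w,f)\|_\infty\lesssim\Lambda^{1-\alpha-\beta}\|w\|_\alpha\|f\|_\beta.$$

Indeed, pairs of blocks far below $\Lambda$ contribute nothing. A pair at frequencies $M\ll\Lambda$ and $N\sim\Lambda$ gains the commutator factor $M/\Lambda$. The only other contributing pairs have $M\sim N\gtrsim\Lambda$, and these are summable.

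Set $\Xi_{s,t}=B(\int_s^tv,\rho(s))(X_s)$. For $s<s'<t$, (3.7) and (3.10) give

$$|\Xi_{s,t}|\lesssim\Lambda^{\kappa-\gamma}|t-s|^{1/2-\kappa},\qquad|\Xi_{s,t}-\Xi_{s,s'}-\Xi_{s',t}|\lesssim\Lambda^{1-\gamma+2\kappa}|t-s|^{3/2-2\kappa}.$$

The Riemann sums of $\Xi$ converge to $\int B(v,\rho)(X)$. Since $\frac32-2\kappa>1$, successive dyadic refinement shows that this integral over $[s,t]$ differs from $\Xi_{s,t}$ by at most a multiple of the second bound. This is the sewing argument of [Gub04].

Summing over intervals of length at most $1/\Lambda$ gives $O(\Lambda^{1/2-\gamma+4\kappa})$. It remains to note that $\|\rho-\rho_{\le\Lambda}\|_\infty\lesssim\Lambda^{-\gamma}$. $\square$

### 4.2 Averaging along Slow Paths

Time averaging removes the logarithms in (3.8). It is essential that the leading constant below does not depend on $R$.

**Lemma 4.2.** Let $M\le N$, $f\in\{u_N,m_N,u_N',m_N'\}$ and $\tilde f\in\{u_M,m_M,u'_M,m'_M\}$. For slow paths $x,y$,

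$$\Big|\int_s^tf(s',x_{s'})\otimes\tilde f(s',y_{s'})\,ds'\Big|\le\big(C_*\nu^2\mathbf 1_{M\ge N/2}+CN^{-1/10}\big)(t-s)+CN^{-3/2+\kappa}, \tag{4.1}$$

$$\Big|\int_s^tQ_N(s',x_{s'})\,ds'\Big|\lesssim N^{-1/11}(t-s)+N^{-5/4+\kappa}. \tag{4.2}$$

*Proof.* We may assume that $N$ is large. Use windows of length $h=N^{-3/2}$; the incomplete window gives the last term of (4.1). On a full window, freeze both paths. This changes the integrand by $O(N^{-1/4})$.

If $M>N^{1/4}$, replace both factors using (3.8), with the densities evaluated at the start of the window. The error is $O(N^{-1/10})$, and we conclude by (3.5) and (3.1).

If $M\le N^{1/4}$, then (3.10) and (3.11) show that $\tilde f$ varies by $O(M^{1/2}h^{1/5})=O(N^{-1/8})$ on the window. The average of $u_N$ over the window is $O(N^{-1/5})$ by (3.10). By (3.8), the same is true of $m_N$. This proves (4.1).

By (3.2), the same proof bounds the integral of $(u_N\odot u_M)(s',x_{s'})$ without the term $C_*\nu^2$.

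For (4.2), use windows of length $N^{-5/4}$. Freezing the path, and freezing $\rho$ in time, costs $O(N^{-1/5})$. The terms $\Theta^H$ with $H<N/16$ interact only with frequencies of $\rho$ above $N/8$, so they contribute $O(N^{-\gamma+\kappa})$ in total. For $H\ge N/16$, the preceding observation shows that the window average of $\Theta^H$ is $O(H^{-1/11})$ in $L^\infty$. Sum over $H$. $\square$

### 4.3 The Linearised Flow

Let $X_t$ and $X'_t$ be trajectories of $v_{\le\Lambda}$ and $v'_{\le\Lambda}$, started from the same deterministic point at time $t_0$. Put

$$X^\theta=\theta X+(1-\theta)X',\qquad\Gamma(t)=\int_0^1\nabla v_{\le\Lambda}(t,X^\theta_t)\,d\theta,\qquad L=\log\Lambda.$$

For $p\ge2$, set $\lambda=C_*p\nu^2L$ with $C_*$ sufficiently large, and define

$$[\![F]\!]=\sup_{t\le T}e^{-\lambda(t-t_0)_+}\|\mathbf 1_{t\le\tau}F(t)\|_{L^p(\Omega)}. \tag{4.3}$$

For processes started at $t_0$, the supremum runs over $t\ge t_0$.

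**Proposition 4.3.** Let $D$ be adapted, with $D(t_0)$ deterministic, and suppose that

$$\dot D=\Gamma D+\sum_{N\le2\Lambda}f_N,\qquad f_N=\dot\phi_N+\psi_N.$$

Here $\phi_N,\psi_N$ are adapted, $\phi_N$ is absolutely continuous, and $\phi_N=0$ for $N\le L^2$. Then, for $\Lambda\ge C$,

$$[\![D]\!]\lesssim|D(t_0)|+L^{-1}[\![\Psi]\!],\qquad\Psi=\sum_N\big(|\psi_N|+N^{\kappa-1}|f_N|+N^{3/2}|\phi_N|\big).$$

*Proof. Step 1: decomposition of each block.* Write $\mathsf P=P_{\le\Lambda}P_{\le n}$ and $\Gamma=\sum_{N\le2\Lambda}\Gamma_N$, where $\Gamma_N=\int_0^1\nabla\mathsf Pu_N(X^\theta)\,d\theta$. For $N\ge2$, (3.6) and the chain rule give $\Gamma_Ndt=dA_N+dS_N+e_Ndt$, where

$$A_N=\int_0^1\nabla\Delta^{-1}\mathsf Pm_N(X^\theta)\,d\theta,\qquad dS_N=-\int_0^1\nabla\Delta^{-1}\mathsf P\,dW_N(X^\theta)\,d\theta,$$

$$e_N=\int_0^1\big(\nabla\Delta^{-1}\mathsf P\Pi\operatorname{div}Q_N-(\dot X^\theta\cdot\nabla)\nabla\Delta^{-1}\mathsf Pm_N\big)(X^\theta)\,d\theta.$$

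The martingales $S_N$ have brackets bounded by $C_*\nu^2dt$. Moreover $S_N$ and $S_M$ are orthogonal if $M\ge4N$, since they involve different Fourier modes.

On the block $N$, the multipliers in $e_N$ are convolutions with kernels of $L^1$ norm at most $C_*$. Also,

$$\dot X^\theta=\sum_M\big(\theta\,\mathsf Pu_M(X)+(1-\theta)\,\mathsf P'u_M'(X')\big).$$

Translates of slow paths are slow, so Lemma 4.2 applies to every term. Only three values of $M$ produce the leading term of (4.1). Consequently there is $N_1\lesssim1$ such that

$$\Big|\int_s^te_N\Big|\le C_*\nu^2(t-s+N^{-1}),\qquad N\ge N_1.$$

Define

$$\beta_N(t)=N\int_{t_0}^te^{-N(t-s)}e_N(s)\,ds,\qquad\alpha_N=A_N+N^{-1}\beta_N,\qquad\zeta_N=N|\alpha_N|+N^{-1}|\Gamma_N|.$$

Integration by parts gives $|\beta_N|\le C_*\nu^2$. By construction,

$$\Gamma_N\,dt=d\alpha_N+dS_N+\beta_N\,dt.$$

After increasing $N_1$, (3.8), (4.1) and Jensen's inequality give, for $N\ge N_1$,

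$$\zeta_N\lesssim\ell_N,\qquad\int_s^t\zeta_N^2\le C_*\nu^2(t-s)+N^{-1},\qquad\sum_{N\ge N_1}|\alpha_N|\le\tfrac14. \tag{4.4}$$

We assume from now on that $L^2\ge N_1$.

*Step 2: removal of the correctors.* Starting from the highest frequency, define

$$Y_{2\Lambda}=D,\qquad Y_{N/2}=(1-\alpha_N)Y_N-\phi_N\quad(N\ge N_1),\qquad Y=Y_{N_1/2}.$$

Let $\Phi=\sum|\phi_N|$, so that $\Phi\le L^{-3}\Psi$. Products of the matrices $1-\alpha_N$, and their inverses, have norm at most $2$. Hence

$$|Y_N|\le2(|Y|+\Phi),\qquad|Y|\le2(|D|+\Phi).$$

By Itô's product rule and downward induction,

$$dY_N=(\Gamma_{\le N}Y_N+f_{\le N})\,dt+dE_N,$$

where $E_{2\Lambda}=0$ and

$$
\begin{aligned}
dE_{N/2}={}&(1-\alpha_N)\,dE_N+dS_N\,Y_N+d\langle S_N,Y_N\rangle\\
&+\big[\Gamma_{<N}(\alpha_NY_N+\phi_N)-\alpha_N(\Gamma_{\le N}Y_N+f_{\le N})+\beta_NY_N+\psi_N\big]dt.
\end{aligned}
$$

Because of the ordering, $\alpha_N$ multiplies $\Gamma_M$ in the last bracket only when $M\le N$. These products satisfy

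$$\sum_{N\ge N_1}\sum_{M\le N}|\alpha_N||\Gamma_M|\le C+\sum_{N_1\le M\le N}\frac MN\zeta_M\zeta_N\le C+2\sum_{N\ge N_1}\zeta_N^2.$$

The martingale part of $Y_N$ involves only those $S_M$ with $M>N$. Orthogonality therefore gives

$$|d\langle S_N,Y_N\rangle|\le C_*\nu^2(|Y|+\Phi)\,dt,\qquad d\langle Y\rangle\le C_*\nu^2L(|Y|^2+\Phi^2)\,dt.$$

Since $\sum\zeta_N^2\lesssim L^3$, the drift of $Y$ is bounded by

$$\Big(C+C_*\nu^2L+C_*\sum\zeta_N^2\Big)|Y|+C\Psi.$$

*Step 3: moments.* Itô's formula and Young's inequality show that the drift of $|Y|^p$ is at most

$$p\,\mathsf g\,|Y|^p+CL^{1-p}\Psi^p,\qquad\mathsf g=C+C_*p\nu^2L+C_*\sum\zeta_N^2.$$

By (4.4) and the choice of $\lambda$, for large $\Lambda$ the process

$$q_t=\sup_{t_0\le s\le t}\int_s^t(\mathsf g-\lambda/2)$$

takes values in $[0,C_*]$. It is absolutely continuous, with $\dot q\ge\mathsf g-\lambda/2$. Apply the product rule to $e^{-pq_t-p\lambda(t-t_0)/2}|Y_t|^p$, stop at $\tau$, and take expectations after localising. We obtain

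$$e^{-p\lambda(t-t_0)/2}\,\mathbb E\mathbf 1_{t\le\tau}|Y_t|^p\lesssim|D(t_0)|^p+[\![\Phi]\!]^p+L^{1-p}[\![\Psi]\!]^p\int_{t_0}^te^{p\lambda(s-t_0)/2}ds.$$

The integral is $O(L^{-1}e^{p\lambda(t-t_0)/2})$, and the claim follows. $\square$

**Corollary 4.4.** Let $\gamma_1=(\gamma+\gamma_0)/2$. There is $c_*>0$, depending only on $d,\gamma,\gamma_0,\rho_\pm$, such that if $T\le c_*\nu^{-2}$ and $\|\rho_0\|_{\gamma_0}\le R$, then

$$\mathbb E\sup_{t\le\tau}\|\rho(t)\|_{\gamma_1}\lesssim1.$$

*Proof.* Apply Proposition 4.3 to the columns of $J=\nabla X$, with $t_0=0$, $X'=X$ and $f_N=0$. If $c_*\le(C_*p^2)^{-1}$, we get $\mathbb E\mathbf 1_{t\le\tau}|J_t(x)|^p\lesssim\Lambda$. Since $|\dot J|\lesssim\Lambda^2|J|$, it follows that $\mathbb E\sup_{t\le\tau}|J_t(x)|^p\lesssim\Lambda^3$.

Let $\bar p=p/(d-1)$. The flow preserves volume and $|J^{-1}|\lesssim|J|^{d-1}$. Hence

$$A=\sup_{\Lambda\ge C}\Lambda^{-4/\bar p}\sup_{t\le\tau}\|\nabla(X_t^{-1})\|_{L^{\bar p}}\qquad\text{satisfies}\qquad\mathbb EA^{\bar p}\lesssim1.$$

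Morrey's inequality and Lemma 4.1 give

$$|\rho(t,x)-\rho(t,y)|\lesssim\big(A\Lambda^{4/\bar p}|x-y|^{1-d/\bar p}\big)^{\gamma_0}+\Lambda^{-\kappa}.$$

Take $\Lambda\sim|x-y|^{-1/\kappa}$, and fix $p$ so large that $\gamma_0(1-d/\bar p-4/(\kappa\bar p))\ge\gamma_1$. $\square$

## 5. Stability

Write $\delta f=f-f'$, and let

$$\mathsf d=\|\delta\rho_0\|_\gamma+\|\delta u_0\|_\infty+\sup_{k\in\mathbb Z^d}(1+|k|)^{d/2-2}|\delta\chi(k)|+\frac1n+\frac1{n'}.$$

**Theorem 5.1.** Under Assumption 3.6 there is $c>0$, with the same dependence as the implicit constants, such that

$$\mathbb E\sup_{t\le\tau}\big(\|\delta\rho\|_\infty+\|\delta u\|_{-\kappa}+\|\delta\Theta\|_{-\kappa}\big)\lesssim\mathsf d^{\,c}.$$

For the proof, fix $p\ge d/\kappa$ and set

$$b=\tfrac12-90\kappa,\qquad a=\tfrac12-80\kappa,\qquad g=\delta\rho\,u'.$$

Then $1-\gamma<b<a<\frac12$ and $\delta m=\Pi(\rho\,\delta u+g)$. Fix $t_0$, and a large $\Lambda$ with $2\Lambda\le n\wedge n'$. Define

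$$\Upsilon(t)=\mathsf d+\sup_{s\le t}\big\|\mathbf 1_{s\le\tau}(\|\delta\rho(s)\|_{2\kappa}+\|\delta u(s)\|_{-a})\big\|_{L^p(\Omega)},\qquad\eta=\Lambda^{-\kappa}+\Lambda^4\Upsilon(t_0).$$

Using (4.3), write $[\![f]\!]_\alpha=[\![\,\|f\|_\alpha\,]\!]$, and similarly for the supremum norm. We will estimate the finite quantities

$$\mathfrak a=[\![\delta\rho]\!]_{-b},\qquad\mathfrak b=\mathfrak a+[\![\delta u]\!]_{-a}+[\![g]\!]_{-b-3\kappa}+\eta,\qquad\mathfrak c=[\![\delta Q]\!]_{-1/2}.$$

Both the weight and the indicator in (4.3) are non-increasing. When estimating at time $t$, we may therefore bound any quantity evaluated at an earlier time by its $[\![\cdot]\!]$ norm.

By the inequalities of Doob and Bernstein,

$$\big\|\sup_{t\le T}\|\delta W_N(t)\|_\infty\big\|_{L^p(\Omega)}\lesssim\mathsf dN^3\lesssim\eta/N,\qquad N\le2\Lambda. \tag{5.1}$$

We have $\partial_t\delta\rho=-\operatorname{div}(\rho\,\delta u+g)$, up to an error $O(\Lambda^{\kappa-a})$ in $C^{-1-a}$ due to the truncations $n,n'$. Thus $[\![\partial_t\delta\rho]\!]_{-1-a}\lesssim\mathfrak b$. For $\sigma=\sigma(t)\ge0$ with $0\le t-\sigma\le2h_H$, this gives

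$$[\![\delta\rho_{\le CH}(t)-\delta\rho_{\le CH}(\sigma)]\!]_\infty\lesssim h_HH^{1+a}\mathfrak b\lesssim H^{-1/2-\kappa}\mathfrak b. \tag{5.2}$$

### 5.1 Products with the Difference of Densities

**Lemma 5.2.** For $F\in\{u',\Theta'\}$, uniformly in $H_1\ge1$,

$$[\![\delta\rho\,F]\!]_{-b-3\kappa}\lesssim H_1\mathfrak a+H_1^{-1/2}\mathfrak b.$$

*Proof.* Write $F=\sum F^H$, with $F^H=u'_H$ or $F^H=\Theta'^H$. By frequency support,

$$P_K(\delta\rho\,F^H)=P_K\big(\delta\rho_{\le8(H\vee K)}F^H\big).$$

By (3.8) and (3.9), the terms with $H\le K\vee H_1$ contribute $O(H_1K^{b+\kappa}\mathfrak a)$ to $[\![P_K(\delta\rho F)]\!]_\infty$.

Let $H>K\vee H_1$ and $\sigma=(t-h_H)_+$. Move $\delta\rho_{\le8H}$ to time $\sigma$ using (5.2). By Lemma 3.8, up to an error $O(H^{-1/2+6\kappa})$, the factor $F^H(t)$ equals $G_1$ or $G_1\odot G_2$. Here $G_1=G'_H$, and $G_2$ is a combination of the fields $U'_M+G'_M$, $M\le H$, with coefficients at most $2$.

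In the resulting main term, bound $\mathbf 1_{t\le\tau}$ by $\mathbf 1_{\sigma\le\tau}$ and condition on $\mathcal F_\sigma$. The conditional mean vanishes by (3.2). At each point $z$, apply Lemma 3.1 with $A\lesssim H^\kappa$ and

$$\bar k\le|\check P_K(z-\cdot)|\,\|\delta\rho_{\le8H}(\sigma)\|_\infty.$$

This gains a factor $(K/H)^{d/2}\le K/H$. Passing to the supremum in $z$ by Bernstein's inequality costs $K^{d/p}\le K^\kappa$. Altogether,

$$[\![P_K(\delta\rho\,F^H)]\!]_\infty\lesssim H^{-1/2}\mathfrak b+\big(H^{b-1/2+6\kappa}+K^{1+\kappa}H^{b+\kappa-1}\big)\mathfrak a.$$

The sum over $H$ is $O(H_1^{-1/2}\mathfrak b+K^{b+2\kappa}\mathfrak a)$. Multiply by $K^{-b-3\kappa}$ and sum over $K$. $\square$

### 5.2 The Difference of the Stresses

Apply Lemma 3.5 to the differences, with $\alpha=a$ and $\sigma=0$. For $N\le\Lambda$, and for any $r=r(t,x)\in I$ with $|r-\rho(t,x)|\lesssim N^{\kappa-\gamma}$, we obtain

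$$\delta m_N(t)=-r^{-1}\int_0^te^{(t-s)\Delta/r}\Delta\Pi g_N(s)\,ds+\mathcal E_N,\qquad r\,\delta u_N=\delta m_N-\Pi g_N+\mathcal E'_N. \tag{5.3}$$

The operators act at constant $r$, and the value $r(t,x)$ is substituted afterwards. The freezing error is $O(N^{a+\kappa-\gamma}\mathfrak b)$. The initial data and, by (5.1), the noises contribute $O(\eta/N)$. Including the contribution of $\delta Q$,

$$[\![\mathcal E_N]\!]_\infty+[\![\mathcal E'_N]\!]_\infty\lesssim N^{-80\kappa}\mathfrak b+N^{-1/2}\mathfrak c. \tag{5.4}$$

**Lemma 5.3.** We have $\mathfrak c\lesssim\mathfrak b$.

*Proof.* Write $\delta Q=\delta\rho\,\Theta'+\rho\,\delta\Theta$. Lemma 5.2 treats the first term, and multiplication by $\rho$ is bounded on $C^{-1/2}$. It thus suffices to prove, uniformly in $H_1$, that

$$[\![\delta\Theta]\!]_{-1/2}\lesssim H_1\mathfrak b+H_1^{-1/3}\mathfrak c. \tag{5.5}$$

By (3.9), up to an error $O(\eta)$ in $C^{-1/2}$, the difference $\delta\Theta$ is the sum of $\delta u_N\odot\tilde u_{N'}$ over $N,N'\le\Lambda$ and $\tilde u\in\{u,u'\}$. Apply $P_K$. The terms with $N\le32K\vee H_1$ contribute $O(H_1K^{a+\kappa}\mathfrak b)$. In all other non-zero terms we have $N/4\le N'\le4N$. We claim that these satisfy

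$$[\![P_K(\delta u_N\odot\tilde u_{N'})]\!]_\infty\lesssim\big(N^{-70\kappa}+K^{1+\kappa}N^{b+\kappa-1}\big)\mathfrak b+N^{-1/3}\mathfrak c. \tag{5.6}$$

Summing over $N$, and then over $K$ with weight $K^{-1/2}$, gives (5.5).

*Reduction.* Let $\sigma_0=(t-2h_N)_+$, and use (5.3) with $r(x)=\rho(\sigma_0,x)$. Times $s<t-h_N$ contribute $O(e^{-cN^{2\kappa}}N^a\mathfrak b)$. Up to an error satisfying (5.4), we can therefore write

$$\delta u_N(t,x)=\int\big(k_s^{r(x)}*g(s)\big)(x)\,\mu(ds).$$

Here $\mu$ is a deterministic measure of bounded mass on $[(t-h_N)_+,t]$, with an atom at $t$. The functions $k_s^r$ and $\partial_rk_s^r$ are matrix kernels at scale $N$, with frequencies below $2N$. They are equivariant under signed permutations.

Use Lemma 3.8 from time $\sigma_0$ to replace $\tilde u_{N'}(t)$ by the corresponding field $G_1$. This costs $O(N^{a-1/2+5\kappa}\mathfrak b)$. It remains to estimate, for fixed $s$,

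$$P_K\big[G_1\odot(k_s^{r(\cdot)}*g(s))\big],\qquad g=\delta\rho\,u'_{\le32N}+\sum_{H>32N}\delta\rho\,u'_H.$$

*The terms with $H>32N$.* Inside the convolution we may replace $\delta\rho$ by $\delta\rho_{\le8H}$. Let $\sigma=(s-h_H)_+$, so that $\sigma\ge\sigma_0$. As in Lemma 5.2, replace the product by $\delta\rho_{\le8H}(\sigma)G'_H$. The errors sum over $H$ to $O(N^{-70\kappa}\mathfrak b)$.

Conditionally on $\mathcal F_\sigma$, the field $G_1$ is Gaussian. By (3.1) and (3.3), its second moment is $O(\ell_N^2)$ on $\{\sigma\le\tau\}$. It is conditionally independent of the centred field $G'_H$, since the two involve different Fourier modes. Their product thus has conditional mean zero.

Apply Lemma 3.1, with $G'_H$ as the decorrelating factor and

$$\bar k\lesssim(|\check P_K|*\omega_N)(z-\cdot)\,\|\delta\rho_{\le8H}(\sigma)\|_\infty.$$

We get $O(K^{1+\kappa}H^{b+\kappa-1}\mathfrak a)$, and the sum over $H$ is consistent with (5.6).

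*The remaining term.* We may replace $\delta\rho$ by $\delta\rho_{\le128N}$. By (5.2) and Lemma 3.8, we may then replace the product by $\varrho\,G_2$, where

$$\varrho=\delta\rho_{\le128N}(\sigma_0),\qquad G_2=\sum_{M\le32N}(U'_M+G'_M),$$

at a cost $O(N^{-70\kappa}\mathfrak b)$. Condition on $\mathcal F_{\sigma_0}$. By Lemma 3.1, the fluctuation about the conditional mean contributes $O(K^{1+\kappa}N^{b+\kappa-1}\mathfrak a)$.

The conditional mean does not vanish. Before applying $P_K$, it equals

$$\int\mathbb E\big[G_1(x)\odot k_s^{r(x)}(x-y)G_2(y)\,\big|\,\mathcal F_{\sigma_0}\big]\varrho(y)\,dy.$$

The covariance of $G_1(x)$ and $G_2(y)$ depends on $x-y$, on $\mathbf r(x)=(\rho,\rho')(\sigma_0,x)$ and on $\rho'(\sigma_0,y)$. By (3.1), it is bounded and Lipschitz in the density parameters. Replacing $\rho'(\sigma_0,y)$ by $\rho'(\sigma_0,x)$ therefore costs $O(N^{b-\gamma}\mathfrak a)$.

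We are left with $(j^{\mathbf r(x)}*\varrho)(x)$, for deterministic kernels satisfying $|j^{\mathbf r}|+|\partial_{\mathbf r}j^{\mathbf r}|\lesssim\omega_N$. These kernels are traceless, and $j^{\mathbf r}(Ox)=Oj^{\mathbf r}(x)O^T$ for every signed permutation $O$. Hence $\int j^{\mathbf r}=0$, and so

$$\|j^{\mathbf r}*\varrho_M\|_\infty+\|\partial_{\mathbf r}j^{\mathbf r}*\varrho_M\|_\infty\lesssim\frac MN\|\varrho_M\|_\infty.$$

For $M\ge32K$, write $P_K=P_KP_{\le M/8}$. The operator $P_{\le M/8}$ annihilates $j^{\mathbf r}*\varrho_M$ when $\mathbf r$ is constant. Since $\mathbf r(\cdot)\in C^\gamma$, it gains a factor $M^{-\gamma}$ on $j^{\mathbf r(\cdot)}*\varrho_M$. The total contribution is thus bounded by a multiple of

$$\Big(\sum_{M\lesssim K}\frac{M^{1+b}}N+\sum_{M\lesssim N}\frac{M^{1+b-\gamma}}N\Big)\mathfrak a\lesssim\Big(\frac{K^{1+b}}N+N^{b-\gamma}\Big)\mathfrak a.$$

This proves (5.6). $\square$

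### 5.3 Closing the Estimates

**Lemma 5.4.** For $\Lambda\ge C$ we have $\mathfrak b\lesssim\mathfrak a+\eta$.

*Proof.* For $N\le\Lambda$, (5.3), (5.4) and Lemma 5.3 give $[\![\delta m_N]\!]_\infty\lesssim N^{b+3\kappa}\mathfrak b$.

Up to time $t_0$, the $L^p(\Omega)$ norm of $\mathbf 1_{t\le\tau}\|\delta m\|_{-a}$ is $O(\Upsilon(t_0))$. Integrating (2.1) from $t_0$ and using (5.1), we therefore also have

$$[\![\delta m_N]\!]_\infty\lesssim\lambda^{-1}N^3\mathfrak b+N^a\eta.$$

Use this bound for $N\le H_2$, the previous one for $H_2<N\le\Lambda$, and (3.8) for $N>\Lambda$. This gives

$$[\![\delta m]\!]_{-a}\lesssim(\lambda^{-1}H_2^3+H_2^{-7\kappa})\mathfrak b+H_2\eta.$$

Since $\delta u=\mathsf T_\rho(\delta m-\Pi g)$, Lemmas 3.4 and 5.2 yield

$$\mathfrak b\lesssim H_1\mathfrak a+H_2\eta+\big(H_1^{-1/2}+H_2^{-7\kappa}+\lambda^{-1}H_2^3\big)\mathfrak b.$$

Choose first $H_1$ and $H_2$, and then $\Lambda$, sufficiently large. $\square$

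The last ingredient bounds a negative norm of $\delta\rho$ by the distance between the flows, in the spirit of [Loe06].

**Lemma 5.5.** For $\Lambda\ge C$ we have $\mathfrak a\lesssim L^{2a-1}\mathfrak b+\eta$.

*Proof.* Times before $t_0$ contribute $O(\eta)$. For later times, let $X,X'$ be the flows of $u_{\le\Lambda},u'_{\le\Lambda}$ started at $t_0$. For each starting point, $D=X-X'$ solves

$$\dot D=\Gamma D+\sum_Nf_N,\qquad f_N=P_{\le\Lambda}\delta u_N(t,X'_t),\qquad D(t_0)=0,$$

and $[\![f_N]\!]\lesssim N^a\mathfrak b$. For $N\le L^2$ take $\psi_N=f_N$. For larger $N$ set

$$\bar X_t=N^3\int_{t-N^{-3}}^tX'_{s\vee t_0}\,ds,\qquad\phi_N=\Delta^{-1}P_{\le\Lambda}(\delta m_N-\delta W_N)(t,\bar X_t),\qquad\psi_N=f_N-\dot\phi_N.$$

As $X'$ is slow, $|\bar X-X'|\lesssim N^{-3+3\kappa}$ and $|\partial_t\bar X|\lesssim N^{3\kappa}$. By (3.6), $\phi_N$ is absolutely continuous, and

$$|\psi_N|\lesssim N^{-2+3\kappa}\|\delta u_N\|_\infty+N^{-1}\|\delta Q_N\|_\infty+N^{-1+3\kappa}\|\delta m_N-\delta W_N\|_\infty.$$

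Thus $[\![\phi_N]\!]\lesssim N^{a-2}\mathfrak b$ and $[\![\psi_N]\!]\lesssim N^{-1/2}\mathfrak b$ for $N>L^2$. Since $a<\frac12$, we find $[\![\Psi]\!]\lesssim L^{2a}\mathfrak b$. Proposition 4.3 gives

$$[\![D]\!]\lesssim L^{2a-1}\mathfrak b,$$

uniformly in the starting point.

Both flows preserve volume. By Lemma 4.1, up to an error $O(\Lambda^{-\kappa}+\|\delta\rho(t_0)\|_\infty)$,

$$\delta\rho_K(t,x)=\int\big(\check P_K(x-X_t(y))-\check P_K(x-X'_t(y))\big)\big(\rho(t,X_t(y))-\rho(t,x)\big)\,dy.$$

The integrand is bounded by a multiple of

$$K^{1-\gamma}|D_t(y)|\,\big(\tilde\omega_K(x-X_t(y))+\tilde\omega_K(x-X'_t(y))\big),\qquad\tilde\omega_K(z)=(1+K|z|)\,\omega_K(z).$$

When $|D|\le1/K$, this follows from the mean value theorem and $\rho\in C^\gamma$. When $|D|>1/K$, estimate the two kernels separately and use $K^{-\gamma}+|D|^\gamma\le2K^{1-\gamma}|D|$.

By Hölder's inequality, the integral is $O(K^{1-\gamma+d/p}\|D_t\|_{L^p(\mathbb T^d)})$. Since $1-\gamma+d/p<b$, Fubini's theorem completes the proof. $\square$

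*Proof of Theorem 5.1.* As $2a<1$, Lemmas 5.4 and 5.5 imply $\mathfrak b\lesssim\eta$ for large $\Lambda$. Define $T_1>0$ by $e^{\lambda T_1}=\Lambda^{\kappa/2}$; it does not depend on $\Lambda$ or $t_0$. For $t\le t_0+T_1$,

$$\big\|\mathbf 1_{t\le\tau}(\|\delta\rho(t)\|_{-b}+\|\delta u(t)\|_{-a})\big\|_{L^p(\Omega)}\lesssim\Lambda^{-\kappa/2}+\Lambda^5\Upsilon(t_0).$$

If $\Upsilon(t_0)$ is small, take $\Lambda\sim\Upsilon(t_0)^{-1/6}$. This is allowed because $\Upsilon\ge1/n+1/n'$. If $\Upsilon(t_0)=0$, let $\Lambda\to\infty$. Interpolating with $\|\delta\rho\|_\gamma\lesssim1$ gives

$$\Upsilon((t_0+T_1)\wedge T)\lesssim\Upsilon(t_0)^c.$$

This bound is trivial when $\Upsilon(t_0)$ is not small. Since $\Upsilon(0)\lesssim\mathsf d$, finitely many iterations give $\Upsilon(T)\lesssim\mathsf d^{\,c}$ with a smaller $c$.

By (3.7) and (3.10), $\|\delta\rho\|_\infty+\|\delta u\|_{-1/2}$ is $\frac15$-Hölder in time. Using a grid of mesh $h$, the expectation of its supremum is $O(h^{-1}\mathsf d^{\,c}+h^{1/5})$. Finally, (3.8) and (3.9) give

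$$\|\delta u\|_{-\kappa}+\|\delta\Theta\|_{-\kappa}\lesssim H\|\delta u\|_{-1/2}+H^{-\kappa/3},\qquad H\le n\wedge n'.$$

Take $h$ and $1/H$ to be suitable small powers of $\mathsf d$. $\square$

## 6. Proof of Theorem 2.3 – Existence, Uniqueness and Convergence

**Lemma 6.1.** Let $n<\infty$, let $\rho_0$ be smooth, and let $u_0\in C^\gamma$. Then there is an $n$-solution, which can be continued for as long as $\|u\|_{-\kappa}$ stays bounded.

*Proof.* We argue pathwise, and here constants may depend on $n$ and on the noise. For $\rho$ as in Lemma 3.5, consider

$$\partial_tw=\Delta\mathsf T_\rho w+F_1+F_2$$

for divergence free fields on $[0,t_1]$. With suprema over time understood, Lemmas 3.4 and 3.5 give

$$\|w\|_{-\kappa}\lesssim\|w(0)\|_{-\kappa}+\|F_1\|_{-2-\kappa}+t_1\|F_2\|_{-\kappa}+t_1^{\gamma/2}\|w\|_{-\kappa}.$$

For small $t_1$ the last term is absorbed. The method of continuity, starting from constant $\rho$, then gives unique solvability.

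Given a divergence free $\tilde u\in L^\infty([0,t_1];C^{-\kappa})$, let $\rho$ be the transport of $\rho_0$ by the smooth field $\tilde u_{\le n}$. Solve the linear problem with $w(0)=\Pi(\rho_0u_0)$ and

$$F_1=\Delta(\mathsf T_\rho-\rho_-^{-1})Z^{\rho_-},\qquad F_2=-\Pi\operatorname{div}(\rho\,\tilde u_{\le n}\odot\tilde u_{\le n}).$$

Set $u=\mathsf T_\rho(w+Z^{\rho_-})$.

Let $\tilde u$ range over a ball. For small $t_1$, the $C^2$ norm and the temporal Hölder constant of $\rho$ are bounded independently of the radius. Two inputs satisfy $\|\delta\rho\|_{C^1}\lesssim t_1\|\delta\tilde u\|_{-\kappa}$. Moreover,

$$\mathsf T_\rho-\mathsf T_{\rho'}=-\mathsf T_\rho\,\Pi\,\delta\rho\,\mathsf T_{\rho'}.$$

Hence $\tilde u\mapsto u$ is a contraction on a large ball when $t_1$ is small.

The construction can be repeated while $\|u\|_{-\kappa}$ is bounded, because $\|\rho\|_{C^2}$ then grows at most exponentially. The result is adapted, by uniqueness of the fixed point. The proof of Proposition 3.7 uses only boundedness in time, and it gives continuity of $u$ in every $C^{-\alpha}$. $\square$

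*Proof of Theorem 2.3.*

*Uniqueness.* Stop both solutions when $\mathcal N$, $\mathcal N'$ or $\mathcal Z$ exceeds a large level. Apply Theorem 5.1 with $\mathsf d=0$, and let the level tend to infinity.

For the other two claims, take $c_*$ from Corollary 4.4 and $T=T_*$. Suppose that Assumption 3.6 holds and that both initial densities are bounded in $C^{\gamma_0}$. Interpolating between Theorem 5.1 and Corollary 4.4 gives

$$\mathbb E\sup_{t\le\tau}\operatorname{dist}(t)\lesssim\mathsf d^{\,c}. \tag{6.1}$$

The time $T_*$ does not depend on the level $R$ in Assumption 3.6.

*Existence.* Let $(\rho^n,u^n)$ be the $n$-solution whose initial velocity is $u_0$ and whose initial density is a positive mollification of $\rho_0$ at scale $1/n$. Stop it at

$$\sigma_n=T_*\wedge\inf\{t:\mathcal N^n(t)\ge R+2\}.$$

For the pair $(n,2n)$ we have $\mathsf d\lesssim n^{\gamma-\gamma_0}$. Apply (6.1) after also stopping $\mathcal Z$ at an arbitrarily large level. Since $\mathcal Z(T_*)<\infty$, we obtain

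$$\sum_n\sup_{t\le\sigma_n\wedge\sigma_{2n}}\operatorname{dist}_{n,2n}(t)<\infty\qquad\text{almost surely}.$$

Fix such a realisation. Choose $n_0$ so that $\mathcal N^{n_0}(0)<R$ and the tail of this series from $n_0$ is less than $\frac12$. Let

$$\varsigma=T_*\wedge\inf\{t:\mathcal N^{n_0}(t)\ge R+1\}.$$

By induction on $n\ge n_0$, we have $\sigma_n\ge\varsigma$ and $\mathcal N^n\le R+\frac32$ on $[0,\varsigma]$. The triples $(\rho^n,u^n,\Theta^n)$ therefore converge uniformly on $[0,\varsigma]$ to a continuous limit $(\rho,u,\Theta)$. If $\varsigma<T_*$, then $\mathcal N(\varsigma)>R$. Hence $0<\tau_R\le\varsigma$.

For $t<T_*$,

$$\{\tau_R>t\}=\Big\{\limsup_n\sup_{s\le t}\mathcal N^n(s)<R\Big\}.$$

So $\tau_R$ is a stopping time, and the limit stopped at $\tau_R$ is adapted.

The bounds (3.8) and (3.9) are uniform in $n$. They show that $u$ is continuous in every $C^{-\alpha}$, and that $\Theta=\lim_Hu_{\le H}\odot u_{\le H}$ in the sense of Definition 2.2. All products in (2.1) pass to the limit, since $\gamma>\kappa$.

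*Convergence.* The hypotheses imply $\mathsf d_j\to0$. By Lemma 3.2, the probability that $\mathcal Z(T_*)>R'$ is $O(1/R')$, uniformly in $j$. Thus (6.1) shows that $\operatorname{dist}_j\to0$ in probability, uniformly up to time $\tau_R\wedge\tau^j_{R+1}$. On the event $\{\tau^j_{R+1}<\tau_R\}$ this distance reaches $1$, so the probability of that event tends to zero. $\square$

*Proof of Corollary 2.4.* We use the following result of [DM19]. On $\mathbb T^2$, for $u_0\in H^1$ and $\rho_0$ valued in $I$, the unforced system has a global solution which satisfies, on bounded time intervals,

$$u\in L^\infty H^1,\qquad\partial_tu\in L^2L^2,\qquad\nabla u\in L^1L^\infty.$$

Its flow is bi-Lipschitz, so $\rho$ is bounded in $C^{\gamma_0}$ and continuous in $C^\gamma$. Also, $u$ is continuous in every $L^q$ with $q<\infty$. It is therefore a solution in the sense of Definition 2.2, with $\chi=0$.

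Choose $\nu_0\le1$ with $c_*\nu_0^{-2}\ge T$, and take $R$ larger than the supremum of $\mathcal N$ on $[0,c_*\nu_0^{-2}]$. Then apply the third part of Theorem 2.3 in the class $\mathcal S_{\nu_0}$ to the constant symbols $\nu\to0$. $\square$
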